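# Fair splittings of paths and stable Kneser hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Alishahi and Meunier on fair splittings of a path into $q$-stable sets, in its strong form and for every $q$. It was known only for powers of two. We also prove Daneshpajouh's conjecture that Kříž's bound holds for almost $r$-stable Kneser hypergraphs. This settles the path version of the Ziegler–Alon–Drewnowski–Łuczak conjecture. The original cyclic version follows up to one color for all parameters, and exactly for most of them. The main tool is a $\mathbb Z_p$-Tucker lemma on a new highly connected complex.

## 1. Problems and results

A set $S\subseteq[n]$ is **$s$-separated** if $|a-b|\ge s$ for all distinct $a,b\in S$. Such sets are also called *almost $s$-stable*, or *$s$-stable in the path*. The set is **$s$-stable** if in addition $\max S-\min S\le n-s$.

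### Fair splittings

**Theorem A.** Let $q\ge2$, and let $[n]$ be partitioned into sets $V_1,\dots,V_t$ of size at least $q-1$. Then there are pairwise disjoint $q$-separated sets $S_1,\dots,S_q$, with sizes differing by at most one, that cover all but exactly $q-1$ elements of each $V_j$ and satisfy
$$\left\lfloor\frac{|V_j|+1}{q}\right\rfloor-1\le |S_i\cap V_j|\le\frac{|V_j|}{q}\qquad\text{for all } i,j.$$

This is Conjecture 1 of Alishahi and Meunier [AM], together with the upper bound they proposed as a strengthening. They proved it when $q$ is a power of two. Black, Cetin, Frick, Pacun and Setiabrata [B+] obtained relaxed versions, for instance with separation $\lfloor q/6\rfloor+1$ in place of $q$.

### Kneser hypergraphs of separated sets

Let $\mathcal F$ be a family of nonempty subsets of $[n]$. The Kneser hypergraph $\mathrm{KG}^r(\mathcal F)$ has vertex set $\mathcal F$, and its edges are the sets of $r$ pairwise disjoint members. Its chromatic number is $0$ if $\mathcal F$ is empty. The colorability defect $\mathrm{cd}^r(\mathcal F)$ is the least number of elements of $[n]$ left uncovered by $r$ disjoint sets, none of which contains a member of $\mathcal F$. Write $\mathcal F_r$ for the family of $r$-separated members of $\mathcal F$.

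**Theorem B.** For every $r\ge2$ and every $\mathcal F$,
$$(r-1)\,\chi(\mathrm{KG}^r(\mathcal F_r))\ge \mathrm{cd}^r(\mathcal F).$$
In particular, for $n\ge rk$, the $r$-uniform Kneser hypergraph of the $r$-separated $k$-subsets of $[n]$ has chromatic number $\lceil (n-r(k-1))/(r-1)\rceil$.

The inequality was conjectured by Daneshpajouh [D1], who showed that it fails for the $r$-stable members. Kříž [K] proved it with $\mathcal F$ in place of $\mathcal F_r$, and Frick [F] with $\mathcal F_2$. The second statement strengthens the Alon–Frankl–Lovász theorem [AFL] and Meunier's theorem on $2$-separated sets [M1]. It was known for powers of two [ADL].

### Kneser hypergraphs of stable sets

Let $\chi_{r,s}(n,k)$ be the chromatic number of the $r$-uniform Kneser hypergraph of the $s$-stable $k$-subsets of $[n]$, where $n\ge\max(r,s)k$. Put
$$E_{r,s}(n,k)=\left\lceil\frac{n-\max(r,s)(k-1)}{r-1}\right\rceil .$$
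The standard colorings [AFL, M1] show that $E_{r,s}(n,k)$ colors suffice, even for all $s$-separated $k$-sets. Ziegler [Z] and Alon, Drewnowski and Łuczak [ADL] conjectured that $\chi_{r,r}=E_{r,r}$. Meunier [M1] conjectured that $\chi_{r,s}=E_{r,s}$ for all $r,s\ge2$. The main exact results so far are the following.

- **$s=r$:** $r$ a power of two [S, ADL].
- **$s<r$:** $s=2$, most cases with $s=3$, and prime powers $r>6s-6$ [F].
- **$s>r\ge3$:** certain families in which $r$ is a power of two; see [D2].
- **$r=2$:** even $s$ [C]; $n\le sk+1$ [M1]; $k=2$ [DMM]; $s\ge4$ with $n\ge2s(k-1)+2$ (Jonsson, see [CPZ]); and $s=3$ with $k=3$ or $n\ge k^3+3k^2$ [CPZ]. In general, [DO] gives $\chi_{2,s}\ge E_{2,s}-(s-2)$.

Write the odd part of $r$ as $q_1\cdots q_w$, where $q_1<\dots<q_w$ are powers of distinct primes. Put
$$\delta(r)=1+q_1+q_1q_2+\dots+q_1\cdots q_{w-1},$$
with $\delta(r)=0$ if $w=0$. For $w\geq 1$ we have $\delta(r)<3r/(2q_w)\le r/2$. Also $\delta(r)\le1$ whenever $r$ has at most one odd prime divisor, so in particular for all $r\le14$.

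**Theorem C.** Let $r\ge2$ and $n\ge rk$.

1. $\chi_{r,r}(n,k)\ge E_{r,r}(n-\delta(r),k)$.
2. $\chi_{r,s}(n,k)=E_{r,s}(n,k)$ for all $s\le r-\delta(r)$.

Since $E_{r,r}(n,k)=2+\lfloor (n-rk)/(r-1)\rfloor$, the value conjectured by Ziegler is never off by more than one. It is exact whenever the remainder of $n-k$ modulo $r-1$ is at least $\delta(r)$.

**Theorem D.** Let $s\ge r\ge2$ and $n\ge sk$.

1. Suppose that $[r,s]$ contains a prime, as it does if $r$ is prime or $s\ge2r-2$. Then $\chi_{r,s}(n,k)\ge E_{r,s}(n-1,k)$. The corresponding hypergraph of $s$-separated sets has chromatic number exactly $E_{r,s}(n,k)$.
2. If $s$ is odd and $n-sk$ is even, then $\chi_{2,s}(n,k)=n-s(k-1)$.

Theorems A and B settle their conjectures completely. Theorems C and D do not settle the cyclic conjectures in full. For example, they leave two possible values for $\chi_{p,p}(n,k)$ when $p$ is an odd prime and $n\equiv k\pmod{p-1}$.

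### Method

We use the labeling idea of Meunier's paper [M2], which builds on [Z]. A tuple of $p$ disjoint sets receives a *level*, obtained by counting, and a *sign*. The sign comes from an equivariant function on the nonempty proper subsets of $\mathbb Z_p$. When there are just enough levels, the resulting parts are forced to be balanced.

In [M2] the labeling lives on the join $\mathbb Z_p^{*n}$, where alternation only guarantees that *consecutive* signs differ. We replace this domain by a complex whose points already describe $p$-separated sets, and we prove that no connectivity is lost.

## 2. Topological tools

We identify a poset with its order complex. "$(-1)$-connected" means nonempty, and every complex is $d$-connected for $d\le-2$. All complexes in the following standard facts are finite. See [Bj, Ma] for (T1)–(T4) and [V] for (T5).

- **(T1)** If $K_1,K_2$ are $d$-connected and $K_1\cap K_2$ is $(d-1)$-connected, then $K_1\cup K_2$ is $d$-connected. In particular, attaching a cone over a $(d-1)$-connected subcomplex preserves $d$-connectedness.
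- **(T2)** For $a,b\ge-2$, the join of an $a$-connected and a $b$-connected complex is $(a+b+2)$-connected.
- **(T3)** (Dold) If an $(N-1)$-connected $\mathbb Z_p$-complex maps equivariantly to a free $\mathbb Z_p$-complex $K$, then $\dim K\ge N$.
- **(T4)** A free $\mathbb Z_2$-complex of dimension at most $d$ maps equivariantly to $S^d$ with the antipodal action. An odd map $S^d\to S^d$ has odd degree.
- **(T5)** (Özaydin, Volovikov) Let $G=(\mathbb Z_p)^a$, and let $W$ be an $N$-dimensional real representation of $G$ with no nonzero fixed vector. Every equivariant map from an $(N-1)$-connected $G$-complex to $W$ has a zero.

## 3. The queue complex

Let $Q_r$ be the set of vectors $x\in\mathbb Z^r$ whose coordinates are $r$ consecutive integers in some order. We call them *queues* and order them coordinatewise. Put
$$h(x)=\min_i x_i,\qquad f(x)=x_1-h(x)\in\{0,\dots,r-1\},$$
and call $h(x)$ the *height* of $x$. Comparing coordinate sums shows that $x<y$ implies $h(x)<h(y)$. Write $\mathbf 1=(1,\dots,1)$, and let $\mathbf e_i$ be the unit vectors.

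**Definition.** For $m\ge1$, the complex $R(r,m)$ has as vertices the queues of heights $0,\dots,m-1$. Its simplices are the chains
$$x^0<x^1<\dots<x^d\quad\text{with}\quad x^d<x^0+m\mathbf 1 .$$

The symmetric group $\mathfrak S_r$ acts by permuting coordinates. It acts freely on queues and preserves heights, and the vertices of a simplex have distinct heights. So it acts freely on $R(r,m)$.

**Theorem 1.** $R(r,m)$ is $(m-2)$-connected.

We need two lemmas. For $w\in\mathbb Z^r$, let $H(w)$ be the largest height of a queue $u\le w$. The function $H$ is monotone and invariant under permutations of the coordinates.

**Lemma 2.** Let $x\in Q_r$ and $w\in\mathbb Z^r$ with $x\le w$. Then
$$Q_r(x,w]=\{u\in Q_r: x<u\le w\}$$
is $(H(w)-h(x)-2)$-connected.

*Proof.* We use induction on $\sum_i(w_i-x_i)$. Put $H=H(w)$. We may assume $H>h(x)$, since otherwise there is nothing to prove.

If some $w_i>H+r-1$, then $w$ and $w-\mathbf e_i$ have the same queues below them, and induction applies. So assume that all coordinates of $w$ lie in $[H,H+r-1]$. If they are distinct, then $w$ is a queue. It is then the greatest element of the poset, which is therefore contractible.

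Otherwise $w_i=w_j$ for some $i\ne j$. A queue has distinct coordinates, so every queue below $w$ is below $w-\mathbf e_i$ or below $w-\mathbf e_j$. These two vectors differ by a transposition. Hence
$$H(w-\mathbf e_i)=H(w-\mathbf e_j)=H,\qquad H(w-\mathbf e_i-\mathbf e_j)\ge H(w-\mathbf 1)=H-1 .$$

If $x_i=w_i$, then every queue $u$ with $x\le u\le w$ satisfies $u\le w-\mathbf e_j$, and induction applies. The case $x_j=w_j$ is symmetric.

In the remaining case $x\le w-\mathbf e_i-\mathbf e_j$. The poset is the union of the down-sets $Q_r(x,w-\mathbf e_i]$ and $Q_r(x,w-\mathbf e_j]$, so its order complex is the union of theirs. By induction both are $(H-h(x)-2)$-connected, and their intersection $Q_r(x,w-\mathbf e_i-\mathbf e_j]$ is $(H-h(x)-3)$-connected. Apply (T1). ∎

A *profile* is a function $c$ from an interval of integers to $\mathbb Z_{\ge0}$ such that $c(l)\ge c(l-1)-1$ wherever both sides are defined.

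**Lemma 3.** Let $r\ge2$, and let $x<y$ be queues of heights $\alpha<\beta$. Let $c$ be a profile on $[\alpha,\beta-1]$ with $c(\alpha)=f(x)$. Then
$$I_c(x,y)=\{u\in Q_r: x<u<y,\ f(u)\le c(h(u))\}$$
is $(\beta-\alpha-3)$-connected.

*Proof.* We use induction on $\beta-\alpha$, and then on $\sum_l c(l)$.

*Case 1: $c(l)>\max(c(l-1)-1,0)$ for some $\alpha<l<\beta$.* Lowering $c(l)$ by one gives a profile $c'$. The elements $u$ of $I_c(x,y)\setminus I_{c'}(x,y)$ satisfy $h(u)=l$ and $f(u)=c(l)$, so they are pairwise incomparable. The link of such a $u$ is the join $I_c(x,u)*I_c(u,y)$, which lies in $I_{c'}(x,y)$. By induction and (T2), this link is $(\beta-\alpha-4)$-connected. By induction, $I_{c'}(x,y)$ is $(\beta-\alpha-3)$-connected. Now add the elements $u$ one at a time and apply (T1).

*Case 2: $c(l)=\max(c(l-1)-1,0)$ for all $\alpha<l<\beta$.* Put $a=x_1$. Then $l+c(l)=\max(a,l)$. Every queue $u\ge x$ has $u_1\ge\max(a,h(u))$. So $I_c(x,y)$ consists of the queues strictly between $x$ and $y$ that lie in
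$$L=\{u\in Q_r: h(u)\ge\alpha,\ u_1=\max(a,h(u))\}.$$
Note that $x\in L$, and that $u_i\ne a$ for $u\in L$ and $i\ge2$.

Define $\varphi(z)=z$ for $z<a$ and $\varphi(z)=z-1$ for $z\ge a$. For integers $z\ne a$ and $z'$,
$$z\le z'\iff\varphi(z)\le\varphi(z').\tag{1}$$
Let $l\ge\alpha$. Since $a\le\alpha+r-1$, the map $\varphi$ sends $[l,l+r-1]\setminus\{\max(a,l)\}$ bijectively onto $[l,l+r-2]$. On $L$, the coordinate $u_1$ is a nondecreasing function of the height. Together with (1), this shows that
$$u\mapsto u'=(\varphi(u_2),\dots,\varphi(u_r))$$
is a height-preserving order isomorphism from $L$ onto the set of queues in $Q_{r-1}$ of height at least $\alpha$.

Define $w=(w_2,\dots,w_r)$ by $w_i=\min(\varphi(y_i),\beta+r-3)$. For $u\in L$, the inequality $u'\le w$ says that $u_i\le y_i$ for $i\ge2$ and that $h(u)\le\beta-1$. Since $y_1\ge\max(a,\beta)$, this is equivalent to $u<y$. Therefore $x'\le w$ and
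$$I_c(x,y)\cong Q_{r-1}(x',w].$$

The numbers $y_2,\dots,y_r$ are distinct and at least $\beta$. So for $1\le j\le r-1$, the $j$-th smallest coordinate of $w$ is at least $\beta+j-2$. Thus $H(w)\ge\beta-1$, and Lemma 2 finishes the proof. ∎

*Proof of Theorem 1.* We use induction on $r$. The complex $R(1,m)$ is a simplex, so let $r\ge2$.

A set $\sigma$ of vertices is a simplex exactly when $\sigma+\mathbb Zm\mathbf 1$ is a chain in $Q_r$. Hence the link of a vertex $u$ is isomorphic to the open interval $(u,u+m\mathbf 1)$ of $Q_r$. The isomorphism adds $m\mathbf 1$ to the vertices of height less than $h(u)$ and fixes the others. It preserves $f$, and it preserves heights modulo $m$.

For an $m$-periodic profile $c$ on $\mathbb Z$, let $R_c$ be the subcomplex induced by the vertices with $f(u)\le c(h(u))$. We show by induction on $c(0)+\dots+c(m-1)$ that $R_c$ is $(m-2)$-connected. The choice $c\equiv r-1$ then gives the theorem.

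If $c\equiv0$, then $u\mapsto(u_2-1,\dots,u_r-1)$ identifies $R_c$ with $R(r-1,m)$.

Otherwise choose $l\in[0,m-1]$ with $c(l)$ maximal, and lower $c$ by one on $l+m\mathbb Z$. The result $c'$ is again a periodic profile. The vertices $u$ of $R_c$ outside $R_{c'}$ have $h(u)=l$ and $f(u)=c(l)$, so no two are adjacent. The link of each in $R_c$ is isomorphic to $I_c(u,u+m\mathbf 1)$, which is $(m-3)$-connected by Lemma 3. Apply (T1). ∎

## 4. From queues to separated sets

A fixed queue $x$ distributes the integers among $r$ owners: $b$ goes to the owner $i$ with $b\equiv x_i+1\pmod r$. We now let the queue vary with $b$.

Let $y:\mathbb R\to Q_r$ be nondecreasing, and suppose that $\tau-y_i(\tau)\to\pm\infty$ as $\tau\to\pm\infty$ for each $i$. For $i\in[r]$ and $j\in\mathbb Z$, put
$$b_{ij}(y)=\min\{b\in\mathbb Z: y_i(b)+rj<b\}.$$

**Lemma 4.**

1. If $b=b_{ij}(y)$, then $y_i$ equals $b-1-rj$ throughout $[b-1,b]$.
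2. $b_{i,j+1}(y)\ge b_{ij}(y)+r$.
3. If $b=b_{ij}(y)=b_{i'j'}(y')$, and $y$ and $y'$ agree at some point of $[b-1,b]$, then $i=i'$.

*Proof.* By the choice of $b$, we have $y_i(b)+rj\le b-1\le y_i(b-1)+rj$. Monotonicity gives part 1.

By definition $b_{i,j+1}\ge b_{ij}$. By part 1, $b_{i,j+1}-b_{ij}=y_i(b_{i,j+1})-y_i(b_{ij})+r\ge r$. This is part 2.

In part 3, the common value of $y$ and $y'$ is a queue whose coordinates $i$ and $i'$ are both congruent to $b-1$ modulo $r$. So $i=i'$. ∎

A *packing* is a tuple $X=(X_1,\dots,X_r)$ of pairwise disjoint subsets of $[n]$. Packings are ordered by coordinatewise inclusion, and $\mathfrak S_r$ permutes their parts.

**Proposition 5.** Let $n\ge1$ and $0\le N\le n$. There are an $(N-1)$-connected simplicial complex $T$ with a free $\mathfrak S_r$-action, and an equivariant assignment of a packing $S(v)$ to each vertex $v$, with the following properties.

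1. The sets $S_i(v)$ are $r$-separated. Their sizes differ by at most one and sum to $n-N$.
2. If $n-N=rk$ with $k\ge1$, then $\max S_i(v)-\min S_i(v)\le n-r+1$.
3. For every simplex $\sigma$, the sets $X_i(\sigma)=\bigcup_{v\in\sigma}S_i(v)$ form a packing.

*Proof.* Write a point of $R(r,N+1)$ as $\xi=\sum_{e=0}^d\lambda_ex^e$, with $x^0<\dots<x^d$ and all $\lambda_e>0$. Cut $[0,n)$ into consecutive half-open intervals of lengths $n\lambda_0,\dots,n\lambda_d$, and let $y_\xi$ take the values $x^0,\dots,x^d$ on them. Extend $y_\xi$ by $x^0$ to the left and by $x^d$ to the right. Put $\pi_i=x_i^d-h(x^d)$ and
$$S_i(\xi)=\{b_{ij}(y_\xi): j\ge0,\ \pi_i+rj<n-N\}.$$
This construction is equivariant. By Lemma 4(1), the listed elements satisfy
$$1\le x_i^0+rj+1\le b_{ij}(y_\xi)\le x_i^d+rj+1\le N+\pi_i+rj+1\le n .\tag{2}$$

The sets are $r$-separated by Lemma 4(2). The size of $S_i(\xi)$ is the number of integers in $[0,n-N-1]$ congruent to $\pi_i$ modulo $r$. Since $(\pi_1,\dots,\pi_r)$ is a permutation of $(0,\dots,r-1)$, property 1 follows.

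If $n-N=rk$, then $j$ runs from $0$ to $k-1$. By (2) and the definition of the queue complex,
$$b_{i,k-1}-b_{i0}\le x_i^d-x_i^0+r(k-1)\le N+1+r(k-1)=n-r+1.$$
This is property 2.

On each closed simplex of $R(r,N+1)$, the cut points depend continuously on $\xi$. So we can choose an iterated barycentric subdivision $T$ such that, for vertices $v,v'$ of a common simplex of $T$, the functions $y_v$ and $y_{v'}$ differ on a subset of $[0,n]$ of measure less than $1$. They then agree somewhere in $[b-1,b]$ for each $b\in[n]$. By Lemma 4(3), $S_i(v)\cap S_{i'}(v')=\emptyset$ for $i\ne i'$, including when $v=v'$. So each $S(v)$ is a packing and property 3 holds. Finally, $T$ is $(N-1)$-connected by Theorem 1. ∎

For a prime $p$, we index the parts of a packing by $\mathbb Z_p$, which acts by cyclic shifts.

**Lemma 6 (separated $\mathbb Z_p$-Tucker lemma).** Let $0\le N\le n$, and let $U$ be an upward closed, $\mathbb Z_p$-invariant set of packings. Suppose that each $X\in U$ has a *sign* in $\mathbb Z_p$ and a *level* in $[N]$ such that:

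- the sign is equivariant and the level is invariant;
- comparable members of $U$ with the same level have the same sign.

Then there is a packing $S\notin U$ whose parts are $p$-separated, with sizes differing by at most one and summing to $n-N$.

*Proof.* Take $T$ from Proposition 5. If every $S(v)$ lies in $U$, then so does every $X(\sigma)$. Send $\sigma$ to the sign and level of $X(\sigma)$. This is an equivariant simplicial map from the barycentric subdivision of $T$ to the join $\mathbb Z_p^{*N}$. That join is free and has dimension $N-1$, which contradicts (T3). ∎

As in [M2], fix an equivariant map $\varepsilon$ from the nonempty proper subsets of $\mathbb Z_p$ to $\mathbb Z_p$. It exists because $\mathbb Z_p$ acts freely on these subsets, so we may choose its value on one representative of each orbit.

## 5. Proof of Theorem A

### The prime case

Let $q=p$ be prime, and put $N=(p-1)t\le n$. Fix a class $V=V_j$ and write $|V|=pa+e$ with $0\le e\le p-1$. For a packing $X$, put
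$$A=\{i:|X_i\cap V|>a\},\qquad B=\{i:|X_i\cap V|\ge a\}.$$
Then $A\subseteq B$, and both sets grow with $X$. Call $X$ *overfull at $V$* if $A\ne\emptyset$ or $|B|\ge e+2$. We give each such $X$ a sign and a level in $[p-1]$.

- **(i)** If $1\le|A|\le e$, the sign is $\varepsilon(A)$ and the level is $|A|$.
- **(ii)** If (i) does not apply and $B\ne\mathbb Z_p$, the sign is $\varepsilon(B)$ and the level is $|B|$. Here either $|A|\ge e+1$ or $|B|\ge e+2$. So the level is at least $e+1$, and it equals $e+1$ only if $A\neq\emptyset$.
- **(iii)** Suppose that (i) does not apply and $B=\mathbb Z_p$. Counting elements of $V$ gives $|A|\le e$, so $A=\emptyset$ and $|X_i\cap V|=a$ for all $i$. Since $X$ is overfull, $e\le p-2$. Since $|V|\ge p-1$, this forces $a\ge1$. The level is $e+1$, and the sign is the index of the part containing the least covered element of $V$.

We check that comparable packings of the same level have the same sign. At a level at most $e$, both are of type (i). Their sets $A$ are nested and of equal size, hence equal. If both are of type (ii), their sets $B$ are equal for the same reason. If both are of type (iii), they coincide on $V$. Finally, a packing of type (ii) and level $e+1$ has one part with more than $a$ elements of $V$ and another with fewer than $a$. It is therefore not comparable to any packing of type (iii).

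Let $U$ be the set of packings that are overfull at some class. It is invariant and upward closed. For $X\in U$, take the least $j$ such that $X$ is overfull at $V_j$. Use the sign defined above, and add $(j-1)(p-1)$ to the level. Lemma 6 gives a packing $S\notin U$ with $p$-separated parts, whose sizes differ by at most one and sum to $n-(p-1)t$.

In a class $V$, every part of $S$ has at most $a$ elements, and at most $e+1$ parts have exactly $a$. Hence
$$\sum_i|S_i\cap V|\le p(a-1)+e+1=|V|-(p-1).$$
Summing over the classes shows that equality holds in each of them. So exactly $p-1$ elements of $V$ are uncovered, $e+1$ parts have $a$ elements of $V$, and the others have $a-1$. The required lower bound $\lfloor(|V|+1)/p\rfloor-1$ is $a-1$ if $e\le p-2$, and $a$ if $e=p-1$. Also $a\le|V|/p$. This proves the prime case.

### Products

We recall the reduction of [AM, Proposition 1]. Suppose that the theorem holds for $q'$ and $q''$, and let $q=q'q''$. Apply it for $q'$ to get sets $Y_1,\dots,Y_{q'}$. Each of them meets each class in at least $\lfloor(|V_j|+1)/q'\rfloor-1\ge q''-1$ elements. Identify each $Y_i$ with $[|Y_i|]$ in increasing order, and apply the theorem to it for $q''$.

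The resulting $q$ sets are $q$-separated in $[n]$. They miss $(q'-1)+q'(q''-1)=q-1$ elements of each class. The upper bounds compose directly. The lower bounds compose because $\lfloor\lfloor z/q'\rfloor/q''\rfloor=\lfloor z/q\rfloor$. This identity and its analogue for ceilings also show that each set has size equal to the floor or the ceiling of $(n-(q-1)t)/q$. ∎

## 6. Proof of Theorem B

Fix a proper coloring of $\mathrm{KG}^r(\mathcal F_r)$ with $t\ge0$ colors. We must show that $\mathrm{cd}^r(\mathcal F)\le(r-1)t$.

**The prime case.** Let $r=p$ and $N=(p-1)t$. We may assume $N\le n$. Let $U$ consist of the packings in which some part contains a member of $\mathcal F_p$. For $X\in U$, let $j$ be the least color of such a member. Let $A$ be the set of $i$ for which $X_i$ contains a member of color $j$. Then $A$ is nonempty, and $A\ne\mathbb Z_p$ because the coloring is proper. Give $X$ the sign $\varepsilon(A)$ and the level $(j-1)(p-1)+|A|$.

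Comparable packings of equal level have the same $j$ and the same $A$. So Lemma 6 gives a packing $S\notin U$ with $p$-separated parts that covers $n-N$ elements. Every subset of a part is $p$-separated, so no part contains any member of $\mathcal F$. Thus $\mathrm{cd}^p(\mathcal F)\le N$.

**Products.** We adapt Kříž's reduction [K]. Let $r=ab$, where the theorem holds for $a$ and $b$. For $Y\subseteq[n]$, let $\mathcal F|Y$ be the family of members of $\mathcal F$ contained in $Y$, on the ground set $Y$. Put
$$\mathcal G=\{Y\subseteq[n]:\mathrm{cd}^b(\mathcal F|Y)>(b-1)t\}.$$

Let $Y\in\mathcal G_a$, and identify $Y$ with $[|Y|]$ in increasing order. Sets that are $b$-separated in $[|Y|]$ are $r$-separated in $[n]$. By the theorem for $b$, the set $Y$ contains $b$ disjoint members of $\mathcal F_r$ of one color. Give $Y$ such a color. This is a proper coloring of $\mathrm{KG}^a(\mathcal G_a)$, since a monochromatic edge would yield $r$ disjoint members of $\mathcal F_r$ of one color.

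By the theorem for $a$, there are disjoint sets $Y_1,\dots,Y_a\notin\mathcal G$ that miss at most $(a-1)t$ elements. Each $Y_i$ has $b$ disjoint subsets that contain no member of $\mathcal F$ and miss at most $(b-1)t$ of its elements. Hence
$$\mathrm{cd}^r(\mathcal F)\le(a-1)t+a(b-1)t=(r-1)t .$$

For the family of all $k$-sets we have $\mathrm{cd}^r=n-r(k-1)$. The coloring $S\mapsto\lceil\min S/(r-1)\rceil$ of the $r$-separated $k$-sets attains the resulting bound. ∎

## 7. Proof of Theorem C

Call $\max S-\min S$ the *width* of $S$. Let $Z(r,d)$ be the following statement.

> For all $k,t\ge1$ and $n=rk+(r-1)(t-1)$, every $t$-coloring of the $r$-separated $k$-subsets of $[n]$ of width at most $n-r+d$ has $r$ pairwise disjoint sets of one color.

Schrijver's theorem [S] is $Z(2,0)$.

**Lemma 7.** $Z(r,1)$ holds for every prime power $r$.

*Proof.* Take $T$ from Proposition 5 with $N=(r-1)(t-1)$. By properties 1 and 2, every $S_i(v)$ has a color. Let $M(v)$ be the $r\times t$ matrix whose $(i,j)$ entry is $1$ if $S_i(v)$ has color $j$, and $0$ otherwise. Extend $M$ affinely over the simplices of $T$. All its row sums are $1$.

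Subtract from each column of $M$ its mean. This gives an equivariant map to the space $W$ of matrices with zero row and column sums, which has dimension $N$. Let the elementary abelian group of order $r$ permute the rows transitively. It fixes no nonzero vector of $W$.

By (T5), there is a point of some simplex $\sigma$ at which all rows of $M$ are equal. Some column $j$ is then entirely positive. So for each $i$ there is a vertex $v_i\in\sigma$ such that $S_i(v_i)$ has color $j$. These $r$ sets are disjoint by property 3. ∎

The next lemma is the reduction of [ADL], with widths tracked in a similar way to [D2].

**Lemma 8.** $Z(a,d)$ and $Z(b,d')$ imply $Z(ab,d+ad')$.

*Proof.* Consider a coloring as in $Z(ab,d+ad')$. Put $K=bk+(b-1)(t-1)$, so that $n=aK+(a-1)(t-1)$. Let $Y=\{y_1<\dots<y_K\}\subseteq[n]$ be $a$-separated, of width at most $n-a+d$. Let $I\subseteq[K]$ be a $b$-separated $k$-set of width at most $K-b+d'$.

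The set $\{y_i:i\in I\}$ is $ab$-separated. At least $b-1-d'$ of the $K-1$ gaps of $Y$ lie outside its span. So its width is at most
$$n-a+d-a(b-1-d')=n-ab+d+ad',$$
and it has a color. By $Z(b,d')$, the set $Y$ contains $b$ disjoint sets of one color. Give $Y$ such a color and apply $Z(a,d)$. ∎

Start with $Z(2,0)$ and Lemma 7. Apply Lemma 8 first to the factors $2$ of $r$, and then with $a=q_w,q_{w-1},\dots,q_1$ in turn. This gives $Z(r,\delta(r))$ for every $r\ge2$.

Now let $n\ge rk$ and $t=1+\lfloor(n-rk)/(r-1)\rfloor$. Then $n\ge rk+(r-1)(t-1)$. So a proper coloring of the $r$-separated $k$-subsets of $[n]$ of width at most $n-r+\delta(r)$ needs at least $t+1=E_{r,r}(n,k)$ colors.

These sets are $(r-\delta(r))$-stable in $[n]$, which proves part 2. They are also $r$-stable in $[n+\delta(r)]$. Replacing $n$ by $n-\delta(r)$ proves part 1 when $n-\delta(r)\ge rk$. Otherwise the claimed bound is at most $1$ and is trivial. ∎

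## 8. Proof of Theorem D

Let $P$ be the space of nonnegative $s\times t$ matrices with row sums $1$ and at most $r-1$ nonzero entries in each column. It is a union of faces of a product of $s$ simplices, and
$$\dim P\le(r-1)t-s$$
when it is nonempty. For a prime $p\in[r,s]$, let $\mathbb Z_p$ cyclically permute the first $p$ rows. This action is free, because a fixed matrix would have a column with at least $p\ge r$ nonzero entries.

### Part 1

Take a proper $t$-coloring of the $r$-uniform Kneser hypergraph of the $s$-separated $k$-subsets of $[n]$ of width at most $n-s+1$. Apply Proposition 5 with $s$ in place of $r$ and with $N=n-sk$. Define $M$ as in Lemma 7. By property 3 and properness, $M$ is an equivariant map $T\to P$. By (T3),
$$(r-1)t-s\ge n-sk,$$
that is, $t\ge E_{r,s}(n,k)$. This proves the statement about separated sets.

The sets used are $s$-stable in $[n+1]$. Replacing $n$ by $n-1$ gives the bound on $\chi_{r,s}(n,k)$ for $n>sk$. For $n=sk$, the $s$ residue classes modulo $s$ already need $\lceil s/(r-1)\rceil$ colors. ∎

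### Part 2

Here $r=2$, $s$ is odd and $m=n-sk$ is even. The case $m=0$ was just treated, so let $m\ge2$. Suppose that there is a proper coloring with $t=m+s-1$ colors. Then $\dim P\le m-1$, and swapping rows $1$ and $2$ is a free involution of $P$. By (T4) there is an equivariant map $g:P\to S^{m-1}$. We will construct an odd map of spheres whose degree is zero.

**Periodic queues.** Let $\Sigma=\{\xi\in\mathbb R^m:\sum_l|\xi_l|=1\}\cong S^{m-1}$, with indices read modulo $m$. For $z=(\theta,\xi)\in\mathbb R\times\Sigma$, define $\tau_l$ for all $l\in\mathbb Z$ by $\tau_0=\theta$ and $\tau_{l+1}=\tau_l+n|\xi_l|$. On $[\tau_l,\tau_{l+1})$, put
$$y_z=\begin{cases}l\mathbf 1+(0,1,2,\dots,s-1)&\text{if }\xi_l>0,\\ l\mathbf 1+(1,0,2,\dots,s-1)&\text{if }\xi_l<0.\end{cases}$$
Then $y_z:\mathbb R\to Q_s$ is nondecreasing, and $y_z(\tau+n)=y_z(\tau)+m\mathbf 1$. Since $n>m$, Lemma 4 applies with $s$ in place of $r$. Since $n=sk+m$, we have $b_{i,j+k}(y_z)=b_{ij}(y_z)+n$. So the numbers $b_{ij}(y_z)$, $j\in\mathbb Z$, reduce modulo $n$ to an $s$-stable $k$-set $S_i(z)$.

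We use two bijections of $\mathbb R\times\Sigma$.

- The map $(\theta,\xi)\mapsto(\theta,-\xi)$ swaps the first two coordinates of $y_z$. It therefore swaps $S_1$ and $S_2$ and fixes the other sets.
- The map $\kappa(\theta,\xi)=(\tau_s,\rho\xi)$, where $(\rho\xi)_l=\xi_{l+s}$, satisfies $y_{\kappa z}=y_z-s\mathbf 1$. It only shifts the index $j$, so it fixes every $S_i$.

**A map to $P$.** Let $d(z,z')$ be the measure of $\{\tau\in[0,n):y_z(\tau)\ne y_{z'}(\tau)\}$. This is a continuous pseudometric, invariant under both bijections. The set where $y_z$ and $y_{z'}$ differ is $n$-periodic. So if $d(z,z')<1$, they agree somewhere in every unit interval. Lemma 4(3) then gives $S_i(z)\cap S_{i'}(z')=\emptyset$ for $i\ne i'$.

Let $C_{ij}$ be the set of $z$ for which $S_i(z)$ has color $j$. Consider the $s\times t$ matrix with entries
$$\max\bigl(0,\tfrac12-d(z,C_{ij})\bigr),$$
where $d(z,\emptyset)=\infty$. Each row is nonzero. Two positive entries in one column would give two disjoint sets of the same color, so each column has at most one. Normalizing the rows gives a continuous map $\Psi:\mathbb R\times\Sigma\to P$. It satisfies $\Psi\circ\kappa=\Psi$, and negating $\xi$ swaps its first two rows.

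**The contradiction.** The map $\psi(\xi)=g(\Psi(0,\xi))$ from $\Sigma$ to $S^{m-1}$ is odd, so it has odd degree by (T4). On the other hand,
$$\psi(\xi)=g\bigl(\Psi(\tau_s,\rho\xi)\bigr),$$
where $\tau_s=n(|\xi_0|+\dots+|\xi_{s-1}|)$ is continuous in $\xi$. Scaling the first argument down to $0$ gives a homotopy from $\psi$ to $\psi\circ\rho$. The map $\rho$ is the $s$-th power of a cyclic shift of $m$ coordinates, so it has degree $(-1)^{s(m-1)}=-1$. Hence $\deg\psi=-\deg\psi$, so $\deg\psi=0$, a contradiction. ∎
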